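\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{DEF}{Definition}
\newtheorem{THEO}{Theorem}
\newtheorem{PROP}{Proposition}
\newtheorem{LEMMA}{Lemma}
\newtheorem{CORO}{Corollary}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\proof{\noindent{\sc Proof. }}
\def\qed{\hfill$\square$\medskip}
\def\area{{\rm area}}
\def\dist{{\rm dist}}

\begin{document}

\centerline{\Large The typical scaling ratio and spirals in Siegel disks.}
\vskip .7cm

We compute the rate at which the critical point $\omega$ of
$P(z)=e^{2i\pi\theta}z+z^2$ returns to itself. For almost every $\theta$,
the linearizing map of the Siegel disk has exponent exactly $1/2$ at
$\omega$, and the closest returns satisfy
$|P^{q_n}(\omega)-\omega|^{1/n}\to e^{-\pi^2/(24\log 2)}$. We also exhibit
quadratic irrationals for which the boundary of the Siegel disk spirals
about $\omega$, and others, of odd period, for which the disk contains no
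triangle with a vertex at $\omega$. This answers two questions asked by Buff
and Henriksen in 1999.
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

\begin{DEF}
For an irrational $\theta=[a_1,a_2,\ldots]$ with convergents $p_n/q_n$, let
$$P_\theta(z)=e^{2i\pi\theta}z+z^2,\qquad \omega_\theta=-e^{2i\pi\theta}/2 .$$
If $P_\theta$ has a Siegel disk $D$, a linearizing map is a conformal
isomorphism $\psi:\D\to D$ fixing $0$. When $\psi$ extends continuously to
$\overline\D$ and $\omega_\theta\in\partial D$, we normalize it by
$\psi(1)=\omega_\theta$.
\end{DEF}

By the work of Douady, Ghys, Herman and \'Swi\c{a}tek (see \cite{d}), this
normalization is possible when the $a_i$ are bounded, and $\partial D$ is
then a quasi-circle. In 1998, McMullen \cite{mcm} showed that if the sequence
$(a_i)$ is eventually periodic, of period $s$, then $\partial D$ is
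asymptotically self-similar at $\omega_\theta$, with a scaling ratio
$\lambda$. The rotation is self-similar too, with ratio
$\alpha=\lim q_n/q_{n+s}$, so that $\psi$ has exponent
$\log|\lambda|/\log\alpha$ at $1$. In 1999, Buff and Henriksen \cite{bh}
proved that $\alpha<|\lambda|$, and that the golden mean Siegel disk contains
a triangle with a vertex at $\omega_\theta$. Gaidashev \cite{g} later gave
further bounds on $|\lambda|$.

In 2004, Petersen and Zakeri \cite{pz} proved that $\partial D$ is a Jordan
curve through $\omega_\theta$ for almost every $\theta$. Renormalization was
extended to rotation numbers of high type by Inou and Shishikura \cite{is},
and to all rotation numbers by Dudko and Lyubich \cite{dl}. In 2026, Dudko,
Lim and Lyubich \cite{dll} proved that the rescaled limits at the critical
value are determined by their combinatorics. These theories show that scaling
constants are universal, but they do not evaluate them. As far as we know,
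all the known values are numerical (see \cite{lp}).

Our main result gives the exact exponent for almost every rotation number.

\begin{THEO}\label{main}
There is a constant $C$ such that for almost every $\theta$, and all
$w\in\overline\D\setminus\{1\}$ sufficiently close to $1$,
$$\Bigl|\,\log|\psi(w)-\omega_\theta|-\tfrac12\log|w-1|\,\Bigr|\le
\sqrt T\,(\log T)^C,\qquad T=\log\frac1{|w-1|}.$$
For real $w$, the same bound holds for a continuous branch of
$\arg(\psi(w)-\omega_\theta)$.
\end{THEO}

So the inequality $\alpha<|\lambda|<1$ becomes, for a typical rotation
number, the equality $|\lambda|=\sqrt\alpha$.

\begin{CORO}
For almost every $\theta$, we have
$|P_\theta^{q_n}(\omega_\theta)-\omega_\theta|=q_n^{-1/2+o(1)}$, and
$$\lim_{n\to\infty}|P_\theta^{q_n}(\omega_\theta)-\omega_\theta|^{1/n}
=e^{-\pi^2/(24\log 2)}\approx 0.5525 .$$
\end{CORO}

Indeed, $P_\theta^{q_n}(\omega_\theta)=\psi(e^{2i\pi q_n\theta})$, the
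distance from $q_n\theta$ to $\mathbb Z$ is comparable to $1/q_{n+1}$, and
$\frac1n\log q_n\to\pi^2/(12\log 2)$ almost everywhere by L\'evy's theorem.
Quadratic irrationals need not follow this law: for the golden mean, the
exponent is numerically about $0.62$.

One says that $\partial D$ spirals if a continuous branch of
$\arg(z-\omega_\theta)$ on $\partial D\setminus\{\omega_\theta\}$ is
unbounded. McMullen proved that this never happens when $s$ is odd. Buff and
Henriksen asked whether it ever happens, and whether an odd period forces the
existence of a triangle (\cite{bh}, questions 1 and 3).

\begin{THEO}\label{spiral}
For every sufficiently large integer $b$, the following holds.
\begin{itemize}
\item[(a)] For $\theta=[b+1,1,b,1,b,\ldots]$, the boundary of the Siegel disk
spirals, and $\lambda$ is not real.
\item[(b)] Let $\theta$ be periodic with the block $b,1,b,\ldots,1,b$ of odd
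length $2m+1$. If $m$ is large enough, the Siegel disk contains no triangle
with a vertex at $\omega_\theta$.
\end{itemize}
\end{THEO}

Combined with the rigidity theorem of \cite{dll}, which is used nowhere else
in this paper, our construction shows that triangles are exceptional.

\begin{CORO}\label{notriangle}
For almost every $\theta$, the Siegel disk of $P_\theta$ contains no triangle
with a vertex at $\omega_\theta$.
\end{CORO}

The exponent $1/2$ comes from the mean value property. The map $\psi$ depends
holomorphically on the multiplier $\mu\in\D$, and at $\mu=0$ it becomes
$1-\sqrt{1-w}$ in a suitable coordinate. The idea of studying Siegel disks
through boundary values in $\mu$ is due to Yoccoz \cite{y}. To turn an average
into an almost sure statement, we show that the geometry at scale $|w-1|=y$
only feels the multiplier up to a precision of about $y^2$. We can then argue
in the spirit of Makarov's theorem on Bloch functions \cite{ma}. A related
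phenomenon outside the Mandelbrot set is the computation of the typical
Lyapunov exponent by Graczyk and \'Swi\c{a}tek \cite{gs}.

\section{Moving the multiplier into the disk.}

The letters $C$ and $c$ denote absolute positive constants, and $B(a,r)$ is
a round disk. The change of variable $z\mapsto\omega_\theta z$ turns
$P_\theta$ into
$$f(z)=\mu(z-z^2/2),$$
with $\mu=e^{2i\pi\theta}$ and critical point $1$. We work in this coordinate
until section 5, and we allow $\mu=e^{2i\pi\tau}$ with $\tau=\theta+it$,
$t\ge0$. Let $H(x)=x+O(x^2)$ be the power series satisfying
$H(\mu x)=f(H(x))$.

When $t>0$, let $u(\tau)\neq0$ be the value at $1$ of the Koenigs coordinate
$\lim\mu^{-k}f^k$. The map $\psi_\tau(w)=H(u(\tau)w)$ is univalent in $\D$,
omits $1$, and extends continuously with $\psi_\tau(1)=1$. Both $u$ and
$\psi_\tau$ are holomorphic in $\mu\in\D$ (see \cite{y}). At $\mu=0$ the
Koenigs coordinate is $z-z^2/2$, which gives the map $1-\sqrt{1-w}$. When
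$\tau=\theta$ is real and of bounded type, $\psi_\theta$ is the normalized
linearizing map and $u(\theta)=\psi_\theta'(0)$.

We set
$$L(\tau,w)=\log(1-\psi_\tau(w)),\qquad
F(\tau)=\frac12\log\frac{\mu\psi_\tau'(\mu)}{\psi_\tau(\mu)}
=\frac12\log\bigl(2\psi_\tau'(\mu)\bigr),$$
where $L(\tau,0)=0$, and where $F$ is defined for $t>0$ and vanishes at
$\mu=0$. We always write $y=1-|w|$. The classical distortion theorems
\cite{po} give
\begin{equation}\label{koebe}
|\partial_wL|\le\frac4y,\qquad |\psi_\tau(w)-1|\ge\frac{|u|\,y^2}{16},\qquad
\Bigl|\log\frac{w\psi_\tau'(w)}{\psi_\tau(w)}\Bigr|\le\log\frac2y .
\end{equation}
In particular $|L|\le4\log(1/y)$. For $0<t\le1/2$, Cauchy's inequality yields
\begin{equation}\label{crude}
|\partial_\tau L|\le\frac Ct\log\frac1y,\qquad |F'(\tau)|\le\frac Ct\log\frac1t .
\end{equation}

The function $F$ describes $L$ below the scale
$d(\tau)=\inf_{k\ge1}|1-\mu^k|$.

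\begin{LEMMA}\label{root}
For $t>0$ and $0<y<1$,
$$\bigl|L(\tau,1-y)-\tfrac12\log y-F(\tau)\bigr|\le
C\Bigl(1+\log^+\frac y{d(\tau)}\Bigr).$$
If $y\le c\,d(\tau)$, then $|\partial_wL(\tau,1-y)|\ge1/(4y)$.
\end{LEMMA}

\proof
Write $d=d(\tau)$ and $\psi=\psi_\tau$. The disk $B=B(\mu,d)$ contains no
point $\mu^{-k}$, $k\ge0$. For large $m$, the simply connected domain
$\psi(\mu^mB)$ therefore avoids the critical values
$\psi(\mu),\ldots,\psi(\mu^m)$ of $f^m$. Pulling it back by $f^m$, we see that
the germ of $\psi$ at $\mu$ extends univalently to $B$. By Koebe's theorem,
for $|w-1|\le cd$,
$$(1-\psi(w))^2=\frac2\mu\bigl(\psi(\mu)-\psi(\mu w)\bigr)
=2\psi'(\mu)(1-w)\bigl(1+O(|w-1|/d)\bigr).$$
Hence $L-\frac12\log(1-w)-F=O(|w-1|/d)$. The branches of the logarithms agree
by continuity from $\mu=0$. The first assertion now follows from
(\ref{koebe}), and the second from Cauchy's inequality.
\qed

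Let a dot denote $\mu\,\partial/\partial\mu$, and put
$$X=\frac{\dot H}{xH'},\qquad g=\frac H{xH'}=1+\sum_{k\ge1}g_kx^k .$$
Differentiating the equation $H(\mu x)=f(H(x))$, we find
\begin{equation}\label{coh}
X(\mu x)-X(x)=g(\mu x)-1,\qquad
X(x)=\sum_{k\ge1}\frac{\mu^k}{\mu^k-1}\,g_kx^k .
\end{equation}
By (\ref{koebe}), $|g_k|\,|u|^k\le Ck$. The coefficients of $H$ are rational
in $\mu$, so all this makes sense also for real $\theta$ of bounded type, and
the series then converges for $|x|<|u|$. The quantity we need to control is
$$M(\tau,w)=\frac{\dot H(uw)}{H(uw)-1}=X(uw)\,w\,\partial_wL .$$
For $t>0$ it is holomorphic in $\mu\in\D$, and for $0<t\le1$ we have
\begin{equation}\label{chain}
\frac1{2i\pi}\,\partial_\tau L=M+\frac{\dot u}u\,w\,\partial_wL,\qquad
|M|\le\frac C{t\,y^3}.
\end{equation}

\section{The sensitivity of a bounded type Siegel disk.}

In this section, $\theta$ is real, $a_i\le N$ for all $i$, and $N\ge16$. We
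write $\psi=\psi_\theta$ and $D=\psi(\D)$. We need the quantitative form of
the quasi-circle theorem.

\begin{THEO}\label{qc}{\sc Douady, Ghys, Herman, \'Swi\c{a}tek, Yoccoz.}
The map $\psi$ extends to a $K$-quasi-conformal homeomorphism $\phi:\C\to\C$
with $\phi(1)=1$ and $K\le(\log N)^C$.
\end{THEO}

Let us recall where this bound comes from. Yoccoz's extension of the
linearizing homeomorphism of the Blaschke model has dilatation at most
$C(1+\log^2a_{n+1})$ on the cells of level $n$ (\cite{pz}, section 6). The
constant is independent of $\theta$, because the real bounds and the
saddle-node estimates are uniform in this compact family (see \cite{z},
section 4). The surgery then gives a homeomorphism of $\C$, with dilatation at
most $C\log^2N$, which sends $(\D,0,1)$ to $(D,0,1)$. On $\D$ it differs from
$\psi$ by a self-map of $\D$, which we extend by reflection.

We denote by $\Lambda$ any number between $1$ and $\exp((\log N)^C)$. Its value
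may change at each occurrence; for instance, $N$, $C^{K^2}$ and $\Lambda^K$ are
all of this form. We will often use quasi-symmetry: a $K'$-quasi-conformal
homeomorphism $h$ of $\C$ satisfies
$$\frac{|h(z_1)-h(z_0)|}{|h(z_2)-h(z_0)|}\le C^{K'}\max(r^{K'},r^{1/K'}),
\qquad r=\frac{|z_1-z_0|}{|z_2-z_0|},$$
and so does a $K'$-quasi-conformal embedding of a disk, on the concentric disk
of half the radius. In particular,
$B(0,1/\Lambda)\subset D\subset B(0,\Lambda)$ and $|u|\ge1/\Lambda$.

\begin{PROP}\label{key}
For all $w\in\D$, we have $|M(\theta,w)|\le\Lambda\,y^{-2}\log(2/y)$.
\end{PROP}

Estimating the series (\ref{coh}) term by term gives a larger power of $1/y$,
and only the exponent $2$ is good enough for us. We will obtain it by comparing
a change of multiplier with the vector field $f^q-{\rm id}$.

Let $q=q_j\ge100$. Recall that any $q$ consecutive powers of $\mu$ are
$2/q$-separated and $2\pi/q$-dense in $S^1$, that $|\mu^q-1|\le2\pi/q$, and
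that $|\mu^k-1|\ge1/(Nk)$ for all $k\ge1$. The pull-backs in the next lemma
are modeled on those of \cite{mcm}.

\begin{LEMMA}\label{field}
There is a compactly supported Lipschitz function $U$, equal to
$f^q-{\rm id}$ near $\overline D$, such that $\nu=\bar\partial U$ satisfies
$$\iint_\Delta\ \sum_{k\ge1}|\nu\circ f^k|\le\Lambda\,q\,\area(\Delta)$$
for every round disk $\Delta$ centered at a point of $\overline D$.
\end{LEMMA}

\proof
\emph{Step 1. There is an $\varepsilon\in[1/\Lambda,1]$ such that for all
$x\in S^1$, the map $f^q$ sends $\phi(B(x,\varepsilon/q))$ into
$\phi(B(x,8/q))$.}

Let $W_1$ and $W_2$ be the components containing $\phi(x)$ of the preimages
by $f^q$ of $\phi(B(\mu^qx,1/q))$ and $\phi(B(\mu^qx,1/(2q)))$. The larger of
these two disks contains at most one of the points $f(1),\ldots,f^q(1)$.
Hence $f^q$ has degree at most $2$ on $W_1$, and the annulus
$\phi^{-1}(W_1\setminus\overline W_2)$ has modulus at least $c/K^2$. This
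annulus surrounds $B(x,1/(2q))\cap\overline\D$. By Teichm\"uller's modulus
theorem \cite{lv}, $\phi^{-1}(W_1)$ contains $B(x,e^{-CK^2}/q)$. Since
$|\mu^qx-x|\le2\pi/q$, the claim follows.

\emph{Step 2. The cut-off.} Let
$\Sigma=\{1+\varepsilon/(2q)\le|z|\le1+\varepsilon/q\}$. Let $d_0$ and $d_1$
be the distances to the bounded and the unbounded component of
$\C\setminus\phi(\Sigma)$, and put
$$U=\frac{d_1}{d_0+d_1}\,(f^q-{\rm id}).$$
Take $z\in\Sigma$, and set $x=z/|z|$ and $r=|\phi(x)-\phi((1-1/q)x)|$. By
quasi-symmetry and step 1, we have $d_0+d_1\ge r/\Lambda$ and
$|f^q-{\rm id}|\le\Lambda r$ at the point $\phi(z)$. The gradient of the
cut-off is at most $1/(d_0+d_1)$. So $|\nu|\le\Lambda$, and $\nu$ is supported
in $\phi(\Sigma)$.

\emph{Step 3. Traps.} Let $D'=2-D$ be the other component of $f^{-1}(D)$, and
let $x_i=\mu^{-i}$, $0\le i<q$. The disk $\phi(B(1,1/q))$ contains none of
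$f(1),\ldots,f^i(1)$, so it carries a branch of $f^{-i}$ sending $1$ to
$\phi(x_i)$. The map $G_i=\phi^{-1}\circ f^{-i}\circ\phi$ is a
$K^2$-quasi-conformal embedding of $B(1,1/q)$, and it is a rotation on the part
lying in $\overline\D$. The map $\iota=\phi^{-1}\circ(2-\phi)$ is
$K^2$-quasi-conformal, and changes distances to $1$ by a factor at most
$\Lambda$.

Apply $G_i\circ\iota$ to the disk $B(1-r/q,r/(2q))$, for a small enough
$r\ge1/\Lambda$. By quasi-symmetry, the image lies in $B(x_i,1/q)$ and contains
a round disk of radius $1/(\Lambda q)$. It is disjoint from $\D$, because $D'$
is disjoint from $D$. Let $B_i$ be the concentric disk of half that radius.
Then $f^i(\phi(B_i))\subset D'$.

If $f^k(z)\in\phi(B_i)$, then $k+i+1$ is the first time the orbit of $z$
enters $D$. Consequently
\begin{equation}\label{mult}
\#\{(i,k):\ f^k(z)\in\phi(B_i)\}\le q\qquad\hbox{for every }z\in\C .
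\end{equation}

\emph{Step 4. Pulling back.} The sets $\Sigma_i=\Sigma\cap B(x_i,8/q)$ cover
$\Sigma$. Let $\Omega_i$ be the exterior of $\overline\D$, slit along the ray
opposite to $x_i$. The set $\Sigma_i\cup B_i$ has hyperbolic diameter at most
$\log\Lambda$ in $\Omega_i$. The same then holds for its image in
$\phi(\Omega_i)$, and $\phi(B_i)$ contains a hyperbolic disk of radius
$1/\Lambda$.

The domain $\phi(\Omega_i)$ is simply connected and avoids the critical orbit.
So every branch $h$ of $f^{-k}$ is univalent on it, and its image avoids
$\overline D$. Koebe's theorem gives
$$\area\ h(\phi(\Sigma_i))\le\Lambda\ \area\ h(\phi(B_i)).$$
It also shows that the diameter of $h(\phi(\Sigma_i\cup B_i))$ is at most
$\Lambda\,\dist(z,\overline D)$, for any point $z$ of this set. Hence, if
$h(\phi(\Sigma_i))$ meets $\Delta$, then $h(\phi(B_i))$ lies in the concentric
disk $\Lambda\Delta$. Summing over $i$, $k$ and $h$, and using (\ref{mult}), we
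obtain the lemma.
\qed

We now prove proposition \ref{key}. For $k\ge0$, let
$\nu_k=(\nu\circ f^k)\,\overline{(f^k)'}/(f^k)'$ and
$$T_k(z)=-\frac1\pi\iint\nu_k(\zeta)\,
\frac{z(z-1)}{\zeta(\zeta-1)(\zeta-z)}\,d\,\area(\zeta).$$
Then $\bar\partial T_k=\nu_k$. The function $T_k$ vanishes at $0$ and $1$, is
$O(|z|)$ at infinity, is holomorphic in $D$, and has modulus of continuity
$O(r\log(1/r))$. Therefore $T_k\circ f-f'T_{k+1}$ is entire, is $O(|z|^2)$ at
infinity, vanishes at $0$, and has zero derivative at $1$. It is thus a
constant multiple of $f$. Similarly, $U=T_0+U(1)z$.

Put $A=(\mu^q-1)^{-1}\sum_{k\ge1}T_k$. For $z\in\overline D$, decompose the
integral into dyadic annuli around $0$, $1$ and $z$, and apply lemma
\ref{field}. We see that the series converges uniformly on $\overline D$, and
that
\begin{equation}\label{A}
|A(z)|\le\Lambda\,q^2\,|z-1|\log\Bigl(2+\frac1{|z-1|}\Bigr).
\end{equation}
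Adding the relations above, we get on $D$
\begin{equation}\label{Aeq}
A\circ f-f'A=f-\frac{U\circ f}{\mu^q-1}.
\end{equation}
The coefficient of $f$ is found by differentiating at $0$, where
$U'(0)=\mu^q-1$.

Consider on $D$ the vector fields $V=\dot H\circ H^{-1}$ and
$R=(xH')\circ H^{-1}$. They satisfy $R\circ f=f'R$ and
$V\circ f-f'V=f-R\circ f$. Write
$$V=A+(\gamma+Y\circ\psi^{-1})R,$$
where $\gamma=-A'(0)$ and $Y$ is holomorphic in $\D$, with $Y(0)=0$. By
(\ref{Aeq}),
$$Y(\mu w)-Y(w)=e(\mu w),\qquad
e(w)=\frac{\psi(\mu^qw)-\psi(w)}{(\mu^q-1)\,w\psi'(w)}-1 .$$
By Koebe's theorem, $|e|\le C$ for $|w|\le1-1/q$. The sum of $|\mu^k-1|^{-2}$
over $(l-1)q<k\le lq$ is at most $C(Nlq)^2$, since these powers of $\mu$ are
$2/q$-separated. Expanding in power series and using the Cauchy--Schwarz
inequality, we obtain for $y\ge2/q$
$$|Y(w)|\le C\Bigl(\sum_{k\ge1}\frac{(1-1/q)^{2k}}{|\mu^k-1|^2}\Bigr)^{1/2}
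\le CNq .$$
Now $M=(V/(z-1))\circ\psi$. Let us write $\gamma_j$ for $\gamma$. From
(\ref{A}) and (\ref{koebe}), we deduce
\begin{equation}\label{almost}
\bigl|M(\theta,w)-\gamma_j\,w\,\partial_wL\bigr|\le\Lambda\,q_j^2\log q_j
\qquad\hbox{for }y\ge2/q_j .
\end{equation}

It remains to bound $\gamma_j$. For the first index $j_0$ with
$q_{j_0}\ge100$, we have $|\gamma_{j_0}|\le\Lambda$ by (\ref{A}). At
$w=1-2/q_j$, quasi-symmetry gives
$\dist(\psi(w),\partial D)\ge|\psi(w)-1|/\Lambda$, whence
$|w\,\partial_wL|\ge q_j/\Lambda$. Comparing (\ref{almost}) for $j$ and $j+1$
at this point, we find $|\gamma_{j+1}-\gamma_j|\le\Lambda q_j\log q_j$. Since
the $q_j$ grow geometrically, $|\gamma_j|\le\Lambda q_j\log q_j$.

Given $w$, apply (\ref{almost}) with the least $j\ge j_0$ such that
$y\ge2/q_j$. Then $q_j\le\Lambda/y$, and proposition \ref{key} follows.

\section{The typical scaling ratio.}

From now on, $n$ is a large integer and $N=n^{10}$, so that
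$\Lambda\le\exp((\log n)^C)$. Let ${\cal B}_n$ be the set of $\theta$ such that
$a_i>N$ for some $i\le n^3$. Its measure is at most $Cn^{-7}$. For an
irrational $\theta\notin{\cal B}_n$, we put
$$\hat\theta=[a_1,\ldots,a_{n^3},1,1,\ldots],$$
so that $|\theta-\hat\theta|\le e^{-n^2}$. A hat marks the objects attached to
$\hat\theta$, to which the previous section applies. We first transfer its
conclusions to a nearby attracting parameter.

\begin{LEMMA}\label{kam}
Let $\theta\notin{\cal B}_n$, $\tau=\theta+ie^{-n^2}$ and
$\eta_n=\exp(-n^{7/4})$.
\begin{itemize}
\item[(a)] There is a $\xi\in S^1$ such that
$|\psi_\tau(w)-\hat\psi(\xi w)|\le\eta_n$ for $y\ge\eta_n$.
\item[(b)] For $y\ge e^{-n}$, we have $|M(\tau,w)|\le\Lambda y^{-2}$.
\end{itemize}
\end{LEMMA}

\proof
Let $t=e^{-n^2}$, $\delta=\exp(-n^{15/8})$ and
$\varepsilon=2i\pi(\tau-\hat\theta)$. Then $f=e^\varepsilon\hat f$ and
$|\varepsilon|\le4\pi t$. Note that $\Lambda\le1/\delta$ and
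$\delta^{-C}|\varepsilon|\le e^{-n^2/2}$.

By (\ref{coh}), $|\hat X|\le\delta^{-C}$ for $|x|\le(1-\delta/2)|\hat u|$. So
$Z(x)=\hat H(xe^{\varepsilon\hat X(x)})$ is univalent for
$|x|<(1-\delta)|\hat u|$. Let $S=Z^{-1}\circ f\circ Z$. Since
$e^\varepsilon\hat H(x)=\hat H(xe^{\varepsilon\hat g(x)})
+O(\delta^{-C}|\varepsilon|^2)$, we have
$$\log\frac{S(x)}{\hat\mu x}=\varepsilon\bigl(\hat X(x)+\hat g(\hat\mu x)
-\hat X(\hat\mu x)\bigr)+O(\delta^{-C}|\varepsilon|^2)$$
for $|x|\le(1-2\delta)|\hat u|$. The bracket equals $1$ by (\ref{coh}). As
$S'(0)=\mu$, the Schwarz lemma gives
$S(x)=\mu x\,(1+O(\delta^{-C}|\varepsilon|^2|x|))$. Hence
$|S(x)|\le(1-t)|x|$, and the Koenigs coordinate of $S$ is
$x\,(1+O(\delta^{-C}|\varepsilon|))$.

Composing its inverse with $Z$, we see that $H$ is defined for
$|x|\le(1-3\delta)|\hat u|$, that it takes its values in $\hat\psi(\D)$ there,
and that
\begin{equation}\label{close}
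|H(x)-\hat H(x)|\le e^{-n^2/2}.
\end{equation}
In particular $H$ omits $1$ on this disk, so $|u|>(1-3\delta)|\hat u|$. On the
other hand, at $x=(1-3\delta)\hat u$, theorem \ref{qc} and (\ref{close}) give
$|H(x)-1|\le\Lambda\delta^{1/K}$. By (\ref{koebe}), this forces
$1-|x/u|\le\Lambda\delta^{1/(2K)}$. Thus
$$\bigl|\,|u/\hat u|-1\bigr|\le\Lambda\delta^{1/(2K)} .$$
Let $\xi$ be the direction of $u/\hat u$. Assertion (a) follows from
(\ref{close}) and the H\"older continuity of $\hat\psi$, because
$\Lambda\delta^{1/(2K^2)}$ is much smaller than $\eta_n$.

For (b), let $x=uw$, so that $|x/\hat u|\le1-y/2$. By (\ref{close}) and the
estimates of Cauchy and Koebe, $|g-\hat g|\le e^{-n^2/4}$ on the disk of radius
$(1-4\delta)|\hat u|$. Hence $|g_k-\hat g_k|\,|x|^k\le e^{-n^2/4}$. Compare the
series (\ref{coh}) for $X$ and $\hat X$. For $k\le e^{2n}$, we have
$|\hat\mu^k-1|\ge1/(Nk)$ and $|\mu^k-\hat\mu^k|\le k|\varepsilon|$, so the
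$k$-th terms differ by at most $e^{-n^2/5}$. For $k>e^{2n}$, both terms are at
most $\Lambda k^2e^{n^2}(1-y/2)^k$. So $|X(x)-\hat X(x)|\le e^{-n^2/6}$. With
(\ref{close}) and (\ref{koebe}), this gives
$|M(\tau,w)-M(\hat\theta,x/\hat u)|\le1$. We conclude by proposition
\ref{key}.
\qed

Let ${\cal E}_n$ be the union of ${\cal B}_n$ and of the set where the
Hardy--Littlewood maximal function of the indicator of ${\cal B}_n$ exceeds
$n^{-2}$. The measure of ${\cal E}_n$ is at most $Cn^{-5}$.

\begin{PROP}\label{bloch}
Let $\theta\notin{\cal E}_n$, $e^{-n}\le t\le e^{1-n}$ and $\tau=\theta+it$.
Then, for $y\ge\sqrt t$,
$$d(\tau)\ge\frac{\sqrt t}\Lambda,\qquad
\Bigl|\frac{\dot u}u\Bigr|\le\frac\Lambda{\sqrt t},\qquad
|\partial_\tau L(\tau,w)|\le\frac\Lambda{y\sqrt t},\qquad
|F'(\tau)|\le\frac{(\log n)^C}t .$$
\end{PROP}

\proof
For $k\le1/t$, the distance from $k\theta$ to $\mathbb Z$ is at least
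$c/(Nk)$. So for $\tau'\in B(\tau,t/2)$, the distance from $k\tau'$ to
$\mathbb Z$ is at least $c\max(kt,1/(Nk))$. This gives
$d(\tau')\ge c\sqrt{t/N}$ on the whole disk $B(\tau,t/2)$.

Fix $w$ with $y\ge e^{-n}$. The function $\log|M(\cdot,w)|$ is subharmonic in
$\mu$. On the line of height $e^{-n^2}$, it is at most $\log(\Lambda y^{-2})$
outside ${\cal B}_n$ by lemma \ref{kam}, and at most $Cn^2$ everywhere by
(\ref{chain}). Seen from $\tau$, the harmonic measure of ${\cal B}_n$ on this
line is at most $Cn^{-2}$. Therefore
$$|M(\tau,w)|\le\Lambda y^{-2}\qquad\hbox{for all }y\ge e^{-n}.$$

Apply (\ref{chain}) at $w=1-y_0$, where $y_0=c\sqrt{t/N}$ and $c$ is small.
There, $|M|\le\Lambda/t$, $|\partial_\tau L|\le Cn/t$ by (\ref{crude}), and
$|\partial_wL|\ge1/(4y_0)$ by lemma \ref{root}. This gives the bound on
$\dot u/u$. Using (\ref{chain}) and (\ref{koebe}) again, we get the bound on
$\partial_\tau L$.

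Finally, choose $y=\Lambda\sqrt t$ so that
$|\partial_\tau L(\tau,1-y)|\le1/t$. By lemma \ref{root}, the holomorphic
function $L(\cdot,1-y)-\frac12\log y-F$ is bounded by $(\log n)^C$ on
$B(\tau,t/2)$. Cauchy's inequality gives the bound on $F'$.
\qed

We can now prove theorem \ref{main}. Using proposition \ref{bloch} outside
${\cal E}_n$, and (\ref{crude}) on ${\cal E}_n$, we obtain
$$\int_0^1|F'(\theta+it)|^2d\theta\le\frac{(\log n)^C}{t^2}
\qquad\hbox{for }e^{-n}\le t\le e^{1-n}.$$
Since $F$ \emph{vanishes at $\mu=0$}, Parseval's formula gives, for
$t_0=e^{-n}$,
$$\int_0^1|F(\theta+it_0)|^2d\theta
=4\int_{t_0}^\infty(t-t_0)\int_0^1|F'(\theta+it)|^2d\theta\,dt\le n(\log n)^C .$$
By the Hardy--Littlewood maximal theorem, $\sup_{t\ge t_0}|F(\theta+it)|^2$
satisfies the same integral bound. Let us take $n=2^k$, and apply Chebyshev's
inequality and the Borel--Cantelli lemma. After increasing $C$, we find that
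for almost every $\theta$ and all small $t$,
\begin{equation}\label{growth}
|F(\theta+it)|\le\sqrt{\log(1/t)}\ \bigl(\log\log(1/t)\bigr)^C .
\end{equation}
Fix a $\theta$ which satisfies (\ref{growth}) and belongs to finitely many of
the sets ${\cal E}_n$.

The bounds on $\dot u/u$ and $\partial_\tau L$ in proposition \ref{bloch} are
integrable at $t=0$. Hence $u(\theta+it)$ has a non-zero limit, and
$\psi_{\theta+it}$ converges locally uniformly to a univalent map $\psi$ which
conjugates the rotation to $f$. Moreover, for small $t$ and $y\ge\sqrt t$,
\begin{equation}\label{frozen}
\bigl|\log(1-\psi(w))-L(\theta+it,w)\bigr|\le
\frac{\sqrt t}y\exp\bigl((\log\log(1/t))^C\bigr).
\end{equation}
Given a small $y$, set $T=\log(1/y)$ and $t=y^2\exp(-(\log T)^{C'})$, with $C'$
so large that the right-hand side of (\ref{frozen}) is at most $1$. Lemma
\ref{root}, the bound on $d(\tau)$ and (\ref{growth}) yield
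\begin{equation}\label{radial}
\bigl|\log(1-\psi(1-y))-\tfrac12\log y\bigr|\le\sqrt T(\log T)^C .
\end{equation}
In particular, $\psi(1-y)$ tends to the critical point, so $\psi(\D)$ is the
whole Siegel disk. The real and imaginary parts of (\ref{radial}) give theorem
\ref{main} for real $w$.

To reach the other points, let $\phi_n(w)=\hat\phi(\xi w)$, where $\xi$ is
given by lemma \ref{kam} and $\hat\phi$ by theorem \ref{qc}. By (\ref{frozen})
with $t=e^{-n^2}$, we have $|\psi-\phi_n|\le2\eta_n$ for $y\ge\eta_n$. So the
oscillation of $\psi$ on a radial segment $\eta_n\le y\le\eta_{n-1}$ is at
most $4\eta_n+\Lambda\eta_{n-1}^{1/K}\le\exp(-n^{5/3})$. Summing, we see that
$\psi$ extends continuously to $\overline\D$, that $\psi(1)=1$, and that
$$\sup_{\overline\D}|\psi-\phi_n|\le\exp(-n^{3/2}).$$
Now let $w\in\overline\D$ satisfy $e^{-n}\le r=|w-1|\le e^{1-n}$. By
quasi-symmetry, the numbers $|\phi_n(w)-\phi_n(1)|$ and
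$|\phi_n(1-r)-\phi_n(1)|$ agree up to a factor $\Lambda$. Both are at least
$r^K/\Lambda$, which is much larger than $\exp(-n^{3/2})$. Hence
$|\psi(w)-1|$ and $|\psi(1-r)-1|$ agree up to a factor $\Lambda$. As
$\log\Lambda\le(\log n)^C$, the proof of theorem \ref{main} is complete.

\section{Spirals, and Siegel disks without triangles.}

The mechanism is the following. For a map close to a parabolic one, the orbit
of the critical value heads roughly towards the fixed point. Renormalization
turns this direction into the angular direction, so each step adds roughly a
quarter turn. If successive rotation numbers have the same sign, these turns
accumulate.

Let us recall the near-parabolic renormalization. Let $p(z)=z(1+z)^2$, with
critical value $v=-4/27$. Let $E$ be the filled ellipse with center $-0.18$,
horizontal semi-axis $1.24$ and vertical semi-axis $1.04$. Let $W$ be the image
of $\widehat\C\setminus E$ by $\zeta\mapsto-4\zeta/(1+\zeta)^2$. The compact
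class ${\cal F}$ consists of the maps $p\circ\varphi^{-1}$, where
$\varphi:W\to\C$ is univalent, $\varphi(0)=0$ and $\varphi'(0)=1$. Consider
$$f(z)=h(e^{2i\pi\beta}z),\qquad h\in{\cal F}\cup\{z+27z^2/16\},\qquad
0<\beta\le\beta_*,$$
where $\beta_*$ is a small absolute constant. We write ${\rm PC}(f)$ for the
closure of the orbit of $v$. We use three results; for the first two, see
\cite{is}, and also \cite{bc} and \cite{sy}, section 2.

\begin{itemize}
\item[(R1)] The map $f$ has a Fatou coordinate $\Phi_f$, with $\Phi_f(v)=1$,
which maps a petal conformally onto a vertical strip containing
$\{0<{\rm Re}\,\zeta<2\}$. It depends continuously on $f$. As $\beta\to0$, it
tends near $v$ to the attracting Fatou coordinate of the limit map.
\item[(R2)] The return map to $\{1/2\le{\rm Re}\,\Phi_f\le3/2\}$ projects by
$ve^{2i\pi\Phi_f}$ to a map
${\cal R}f(z)=({\cal R}_\beta h)(e^{-2i\pi/\beta}z)$. Here
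${\cal R}_\beta h\in{\cal F}$ depends continuously on $(\beta,h)$. The set
${\cal R}_\beta({\cal F})$ is bounded for the Teichm\"uller metric, and
${\cal R}_\beta$ is a uniform contraction for this metric. In particular, the
only bi-infinite orbit of ${\cal R}_\beta$ in ${\cal F}$ is its fixed point.
\item[(R3)] Let $\beta_0=\beta$ and $\beta_{k+1}=\dist(1/\beta_k,\mathbb Z)$.
If $\beta$ is of bounded type and $\beta_k\le\beta_*$ for all $k$, then
${\rm PC}(f)$ is a Jordan curve (\cite{c}, trichotomy theorem).
\end{itemize}

The change of variable
$$\chi_f(z)=\Phi_f^{-1}\Bigl(1+\frac1{2i\pi}\log\frac zv\Bigr)$$
is univalent on $B(v,|v|/2)$ and fixes $v$. Since ${\cal R}f$ is a return map,
$\chi_f$ sends the points of ${\rm PC}({\cal R}f)$ in this disk into
${\rm PC}(f)$. Estimates of the following kind appear in \cite{is}, section 5.
The one we need has a short proof.

\begin{LEMMA}\label{quarter}
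If $h\in{\cal F}$ and $\beta$ is small enough, then $|\chi_f'(v)|<1/4$ and
${\rm Im}\,\chi_f'(v)>0$.
\end{LEMMA}

\proof
Conjugate $h$ by $z\mapsto-4/z$. The critical value becomes $27$, and $h$
becomes $\tilde h=Q\circ\tilde\varphi^{-1}$, where
$$Q(\zeta)=\zeta\,\frac{(1+1/\zeta)^6}{(1-1/\zeta)^4},\qquad
\tilde\varphi(\zeta)=\zeta+c_0+O(1/\zeta).$$
The map $\tilde\varphi$ is univalent and does not vanish for $|\zeta|>1.42$.
Let $|\zeta|\ge24$ and $\rho=(24/|\zeta|)^2$. The area theorem and the
distortion theorem for such maps \cite{po} give
$$|c_0|\le2.84,\qquad|\tilde\varphi(\zeta)-\zeta|<3,\qquad
|\log\tilde\varphi'(\zeta)|\le0.004\,\rho .$$
The Laurent series $Q=\zeta+10+49/\zeta+\cdots$ has positive coefficients.
Since $Q(24)<36.4$ and $Q'(24)>0.887$, we have
$$|Q(\zeta)-\zeta-10|<2.4,\qquad|\log Q'(\zeta)|\le0.12\,\rho .$$
By induction, the orbit $z_j=\tilde h^j(27)$ satisfies
${\rm Re}\,z_j\ge27+4j$, and $|\tilde\varphi^{-1}(z_j)|\ge24+4j$. Hence
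$$\sum_{j\ge0}|\log\tilde h'(z_j)|\le0.124\sum_{k\ge6}\frac{36}{k^2}<0.82 .$$
As $\tilde h(z)=z+10-c_0+O(1/z)$, its attracting Fatou coordinate $\Phi$
satisfies $\Phi'(27)=(10-c_0)^{-1}\prod\tilde h'(z_j)$. Therefore
$$|\arg\Phi'(27)|<0.82+\arcsin0.284<1.2,\qquad|\Phi'(27)|>0.034 .$$
By (R1) and compactness, $\chi_f'(v)$ tends to $i/(54\pi\Phi'(27))$ as
$\beta\to0$, uniformly in $h$. The lemma follows.
\qed

We decrease $\beta_*$ accordingly. By Koebe's theorem, there is a disk $B_0$
centered at $v$ on which all these maps satisfy $|\chi_f'|\le1/2$.

Fix $b\ge1/\beta_*$, and let $\theta_*=[b+1,1,b,1,b,\ldots]$. Then
$1/\theta_*=b+2-\theta_*$, so ${\cal R}$ preserves the rotation number
$\theta_*$. By (R2), it has a fixed point $f_*$ with this rotation number.

More generally, suppose that $a_1\ge b$, that each $a_i$ belongs to
$\{1,b,b+1\}$, and that no two consecutive $a_i$ equal $1$. Let $f_0$ be
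$P_\theta$, rescaled to have critical value $v$. Define $f_{k+1}={\cal R}f_k$,
conjugated by $z\mapsto\bar z$ if its rotation number, taken in $(-1/2,1/2)$,
is negative. Let $\chi_k$ be the corresponding conformal or anti-conformal
change of variable. For $a'\ge b$, we have
$$-1/[a,1,a',\ldots]\equiv[a'+1,\ldots],\qquad
-1/[a,a',\ldots]\equiv-[a',\ldots]\pmod 1 .$$
So all the $f_k$ are defined. In the middle of a long block
$1,b,1,b,\ldots$, no conjugation occurs, and the rotation numbers are close to
$\theta_*$.

\begin{LEMMA}\label{limit}
Let $\theta_m$ be a sequence of such numbers, and let $D_m$ be the Siegel disks
of the maps $f_0$. Let $k_m\to\infty$ be levels in the middle of blocks
$1,b,1,b,\ldots$ whose lengths tend to infinity. There are numbers
$\sigma_m$, with $|\sigma_m|\le C2^{-k_m}$, such that a subsequence of the
curves $(\partial D_m-v)/\sigma_m$ converges to a quasi-circle $S$ through $0$
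and $\infty$, along which $\arg z$ is unbounded near $0$.
\end{LEMMA}

\proof
By compactness and (R2), $f_{k_m+i}\to f_*$ for every fixed integer $i$. Let
$\Psi_m=\chi_0\circ\cdots\circ\chi_{k_m-1}$ on $B_0$. After reflecting the
plane of $f_0$ if necessary, we may assume that it is conformal. Put
$\sigma_m=\Psi_m'(v)$.

The $i$ innermost factors of $\Psi_m$ tend to $\chi_{f_*}$. The others act on a
set of diameter $O(2^{-i})$, where they are almost affine by Koebe's theorem.
So $(\Psi_m-v)/\sigma_m$ converges to the Koenigs coordinate $\Psi$ of
$\chi_{f_*}$. It conjugates $\chi_{f_*}$ to the multiplication by
$\sigma=\chi_{f_*}'(v)$.

The curves $\partial D_m$ are uniform quasi-circles by theorem \ref{qc}. So a
subsequence of the rescaled curves converges, as parametrized curves, to a
quasi-circle $S$ through $0$ and $\infty$. Each point of the critical orbit of
$f_*$ is a limit of points of ${\rm PC}(f_{k_m})$. Hence $S$ contains
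$\Gamma=\Psi({\rm PC}(f_*)\cap B_0)$. By (R3), $\Gamma$ contains a
neighborhood of $0$ in $S$. Moreover $\sigma\Gamma\subset\Gamma$.

It follows that multiplication by $\sigma^2$ maps each of the two germs of arcs
of $S$ issuing from $0$ into itself. Take a point $z$ on one of them. The
argument varies by the same amount on each subarc from $\sigma^{2j}z$ to
$\sigma^{2j+2}z$. This amount is congruent to $2\arg\sigma$ modulo $2\pi$, so
it is not zero by lemma \ref{quarter}.
\qed

Let us prove theorem \ref{spiral}. Recall that
$P_\theta(z)-P_\theta(\omega_\theta)=(z-\omega_\theta)^2$, and that $P_\theta$
is a homeomorphism of $\partial D$. So arguments at the critical value are
twice those at the critical point.

For (a), apply lemma \ref{limit} with $\theta_m=\theta_*$. The argument has
arbitrarily large oscillations along $\partial D$, so $\partial D$ spirals. If
$\lambda$ were real, McMullen's theorem would show that every limit of
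blow-ups of $\partial D$ at $\omega_\theta$ is invariant under a real dilation.
The same would hold for $S$, and the argument would be bounded on $S$.

For (b), let $\theta_m$ be the number in the statement. Its minimal period is
$2m+1$, since the pair $b,b$ occurs once per period. Suppose that there is a
triangle for infinitely many $m$. For these $m$, the curve $\partial D_m$ avoids
a ray issuing from $v$, inside some disk $B(v,r_m)$. So the argument oscillates
by at most $2\pi$ on each arc of $\partial D_m\setminus\{v\}$ in this disk. The
block recurs periodically, so we can choose $k_m$ in the middle of one of its
occurrences, with $2^{-k_m}/r_m\to0$. The argument then oscillates by at most
$2\pi$ on each compact arc of $S\setminus\{0,\infty\}$. This contradicts lemma
\ref{limit}, and proves theorem \ref{spiral}.

\medskip
For corollary \ref{notriangle}, we use the following results on arbitrary
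irrational rotation numbers (\cite{dl}, section 1.2, and \cite{dll}, section
1.3). The iterates of $P_\theta$, rescaled about the critical value along any
sequence of levels tending to infinity, have a convergent subsequence. The
limit is a semigroup of transcendental maps, called a neutral cascade, whose
combinatorics is the limit of the combinatorics around these levels. Two
neutral cascades with the same combinatorics are affinely conjugate.

The continued fraction of almost every $\theta$ contains arbitrarily long
blocks $1,b,1,b,\ldots$. Rescale at levels in the middle of these blocks. Up to
a reflection, the limit is affinely conjugate to a cascade obtained from
$\theta_*$. The conjugacy fixes the base point $0$, which is the only critical
value common to all the maps of the cascade.

For $\theta_*$, the orbit of $0$ is dense in a linear image of a curve $S$ of
lemma \ref{limit}. Indeed, this orbit corresponds to a dense subset of the line
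in the rescaled linearizing coordinate, which is uniformly quasi-symmetric.
So the orbit of $0$ enters every open sector with vertex $0$, and the same is
true for the cascade obtained from $\theta$. But if $D$ contained a triangle
with a vertex at $\omega_\theta$, it would contain a small sector at the
critical value. The critical orbit avoids $D$, so the limit orbit would avoid
an open sector. This proves the corollary.

\section{Questions.}

The logarithmic factor in theorem \ref{main} comes mostly from the dependence
on $N$ in proposition \ref{key}.

\vskip.3cm
\noindent{\bf Question 1:} {\em Do $\log|\psi(1-y)-\omega_\theta|-\frac12\log y$
and $\arg(\psi(1-y)-\omega_\theta)$ satisfy a central limit theorem and a law of
the iterated logarithm?}

\vskip.3cm
\noindent They are the real and imaginary parts of one holomorphic function of
the multiplier, so the two variances should be equal.

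We have not decided whether every even period produces a spiral, which is
question 2 of \cite{bh}. A statistical version may be easier.

\vskip.3cm
\noindent{\bf Question 2:} {\em Order the periodic continued fractions of even
period by decreasing $\alpha$. Is $\lambda$ non-real, with
$|\lambda|=\alpha^{1/2+o(1)}$, along a set of density one?}

\vskip.3cm
For a polynomial with a single critical point, of degree $d$, the limit of the
linearizing maps at $\mu=0$ is $1-(1-w)^{1/d}$.

\vskip.3cm
\noindent{\bf Question 3:} {\em Is $1/d$ the typical exponent at every critical
point of degree $d$ on the boundary of a Siegel disk which contains no other
critical point?}

\end{document}
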